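\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HM}{H_{\mathrm{mot}}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\CHb}{\overline{\mathrm{CH}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
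\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Heegner points and the higher $K$-theory of abelian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve of analytic rank one and $F$ an abelian number field. We prove that the product $E(\Q)\otimes K_m(F)\rightarrow K_m(E_F)$ has torsion image for all $m\geq 2$, as predicted by Beilinson's conjectures. The proof rests on a generating series of Heegner points with values in motivic cohomology.
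\end{abstract}

\maketitle

\section{Introduction}

Borel \cite{Borel} determined the higher $K$-groups of a number field $F$ up to torsion. The group $K_m(F)\otimes\Q$ vanishes for even $m\geq2$, while for $n\geq2$ the group $K_{2n-1}(F)\otimes\Q=\HM^1(F,n)$ is finite dimensional and is detected by a regulator; here $\HM^i(X,j)$ denotes motivic cohomology with coefficients in $\Q(j)$. Beilinson \cite{Bei1} conjectured that regulators are also injective for varieties over $F$. This half of his conjectures asks for relations in $K$-theory rather than for elements, and it is open already for curves. If $C/F$ is a smooth, projective, geometrically connected curve, the regulator of a class in $\HM^3(C,n+1)$ depends only on its push-forward to $F$, so in this degree the conjecture reads as follows.

\begin{conjecture}[Beilinson]\label{conj}
For $n\geq2$, the push-forward $\HM^3(C,n+1)\rightarrow\HM^1(F,n)$ is an isomorphism.
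\end{conjecture}

The simplest classes in the kernel are products. If $E$ is an elliptic curve, $P\in E(F)$ and $\xi\in\HM^1(F,n)$, then Conjecture \ref{conj} predicts that
\begin{equation}\label{prediction}
([P]-[0])\cup\xi=0\qquad\text{in }\HM^3(E_F,n+1).
\end{equation}
In the language of mixed motives, this says that the Yoneda product of two extensions vanishes, there being no $\mathrm{Ext}^2$ over a number field. Formula \eqref{prediction} is obvious if $P$ is a torsion point. Otherwise, one has to produce an element of $K_{2n}(F(E))\otimes\Q$ with prescribed residues; the residue map is studied by de Jeu in \cite{dJ}. The analogue of Conjecture \ref{conj} for $n=1$ is Bloch's conjecture on $SK_1$ \cite{Bloch}. Work on these groups, from \cite{Raskind} to \cite{HS}, has mostly concerned torsion and divisibility, which do not control a uniquely divisible subgroup. We are not aware of an earlier general result on \eqref{prediction} with $P$ of infinite order and $\xi\neq0$.

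In this paper we prove \eqref{prediction}, for all $n\geq 2$, when $P$ is a rational point of an elliptic curve over $\Q$ of analytic rank one and $F$ is abelian. This follows from a statement on modular curves. Fix integers $N,f\geq1$ and put $L=\Q(\mu_f)$. Let $K$ be an imaginary quadratic field in which all primes dividing $Nf$ split, and let $H$ be its Hilbert class field. A Heegner point $Q\in X_0(N)(H)$ is a point represented by a cyclic $N$-isogeny between elliptic curves with complex multiplication by $\cO_K$. Our main result, which is Theorem \ref{main} below, is the following.

\begin{theorem}\label{thmintro}
For every $n\geq2$ and every $\xi\in\HM^1(HL,n)$ we have
\[\sum_{\sigma\in\Gal(HL/L)}([\sigma Q]-[\infty])\cup\sigma\xi=0\qquad\text{in }\HM^3(X_0(N)_{HL},n+1).\]
\end{theorem}

Together with the theorems of Gross--Zagier and Kolyvagin, this gives:

\begin{corollary}\label{corintro}
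Let $E/\Q$ be an elliptic curve with $\mathrm{ord}_{s=1}L(E,s)=1$, let $F$ be a finite abelian extension of $\Q$ and let $m\geq2$. Then for all $P\in E(\Q)$ and all $\xi\in K_m(F)$ the product $([\cO_P]-[\cO_0])\cdot\xi$ is a torsion element of $K_m(E_F)$.
\end{corollary}

Let us describe the proof. Following Deninger \cite{Den}, the values of Beilinson's Eisenstein symbol at CM points span $\HM^1(HL,n)$ (Section \ref{sec:Eis}). We weight the CM points of the open curve $Y_0(N)$ by these values, and arrange the resulting classes in a generating series indexed by binary quadratic forms. Its Fourier--Jacobi coefficients are Jacobi forms (Sections \ref{sec:Hecke} and \ref{sec:Jacobi}), by an analogue of the Gross--Kohnen--Zagier theorem \cite{GKZ}. A convergence theorem of Aoki, Ibukiyama and Poor \cite{AIP} then shows that the series is a Siegel cusp form of weight $n+1$. On the other hand, multiplying the index by a suitable prime $\ell$ multiplies a coefficient by about $\ell^{2n-1}$, because of the Hecke eigenvalue of the Eisenstein symbol. This is too fast for a cusp form, so the coefficient vanishes (Section \ref{sec:vanishing}).

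\begin{remark}
Generating series of special cycles in genus two are due to Kudla \cite{Kudla}. The method of proving their modularity one Fourier--Jacobi coefficient at a time is due to W.~Zhang \cite{Zhang}, and was completed by Bruinier and Westerholt-Raum \cite{BR}. Automorphic methods are used in a different way to kill classes in Chow groups in \cite{QZ}. In higher weight, the Gross--Kohnen--Zagier theorem in Chow groups is the subject of a recent preprint of Du \cite{Du}, who also obtains Heegner cycles by restricting graphs of isogenies. We only need relations among these graphs modulo fibrewise homologically trivial cycles. For this weaker statement we give a short proof, independent of \cite{Du}, which uses the compactification of spaces of maps by sections of line bundles, as in \cite{Giv}.
\end{remark}

\section{Eisenstein symbols}\label{sec:Eis}

In this section we collect the facts we need on the Eisenstein symbol, following \cite{Bei2} and \cite{Den}.

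Fix $\Qb\subset\C$ and an integer $n\geq2$, and put $a=n-1$. Chow groups have rational coefficients. Varieties and stacks are over $\Qb$ unless otherwise stated; this loses nothing, since base change from a number field to $\Qb$ is injective on rational motivic cohomology. Put $\cK=\HM^1(\Qb,n)$, so that $\HM^1(F,n)=\cK^{\Gal(\Qb/F)}$, and let $\reg:\cK\rightarrow i^a\R$ be Beilinson's regulator. By Borel's theorem (\cite{Borel}, \cite{Burgos}), an element $\xi\in\cK$ is zero if and only if $\reg(\sigma\xi)=0$ for all $\sigma\in\Gal(\Qb/\Q)$, and $\dim\HM^1(F,n)=[F:\Q]/2$ if $F$ is totally imaginary.

For an elliptic curve $E\rightarrow S$, write $E^r$ for its $r$-fold fibre product. Let $\varepsilon_E$ be the projector attached to the character of $\{\pm1\}^r\rtimes\mathfrak S_r$ which is the product on $\{\pm1\}^r$ and the sign on $\mathfrak S_r$. In the cohomology of a fibre it cuts out $\Sym^rH^1\subset H^r$.

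For a lattice $\Lambda\subset\C$ put $\langle z,z'\rangle=\mathrm{Im}(\bar zz')/\vol(\Lambda)$, and for a torsion point $t\in\C/\Lambda$ consider the absolutely convergent series
\[\cG(\Lambda,t)=\vol(\Lambda)^n\sum_{0\neq\gamma\in\Lambda}\frac{e^{2\pi i\langle t,\gamma\rangle}}{|\gamma|^{2n}}.\]
The Eisenstein symbol attaches to a divisor of degree zero supported on torsion sections of $E\rightarrow S$ a class in $\varepsilon_E\HM^{2a+1}(E^{2a},2a+1)$. It is defined over $\Q$ and is compatible with base change. Its regulator on a fibre $\C/\Lambda$ is a combination of Eisenstein--Kronecker series; see \cite{Bei2}, \cite{Den}, or the formula at the end of \cite[\S3]{BC}. After a rational normalization depending on the level, the component of type $(a,a)$ is a fixed non-zero multiple of the value of $\vol(\Lambda)^{-a}\cG(\Lambda,\cdot)$ on the divisor. Since $\sum_{2t'=0}\cG(\Lambda,t')=4^{1-n}\cG(\Lambda,0)$, the function $\cG(\Lambda,\cdot)$ takes the value $\cG(\Lambda,t)$ on the degree zero divisor
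\[(t)-\frac{1}{4-4^{1-n}}\Big(\sum_{2t'=0}(t')-4^{1-n}(0)\Big).\]
We write $\Eis(t)$ for the Eisenstein symbol of this divisor.

Suppose now that $E$ is defined over $\Qb$. For $c\in\CH^a(E^{2a})$, the push-forward of $\Eis(t)\cup c$ is an element of $\cK$. The regulator of $\Eis(t)$ lies in $H^{2a}(E^{2a}(\C),\C/\R(2a+1))$, on which $c$ acts through its Betti class. Hence, by Borel's theorem, \emph{this element of $\cK$ depends only on the cohomology class of $\varepsilon_Ec$}. An element $\theta\in\End(E)\otimes\Q$ of trace zero defines a divisor class in $\Sym^2H^1\subset H^2(E^2)$, and thus an algebraic class $\theta^a\in\Sym^{2a}H^1$. We denote by $[E,t,\theta]\in\cK$ the corresponding element. Its formation commutes with $\Gal(\Qb/\Q)$, and the formula just recalled gives
\begin{equation}\label{regulator}
\reg[E,t,\theta]=c_n\cdot\theta^a\cdot\cG(\Lambda,t).
\end{equation}
Here $E(\C)=\C/\Lambda$, the constant $c_n\neq0$ depends only on $n$, and on the right $\theta$ denotes the scalar by which $\theta$ acts on the Lie algebra. We transport elements $\theta$ along isogenies without changing notation; this does not change the scalar.

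Let $v:E_2\rightarrow E_3$ be a cyclic isogeny of degree $f^2$. Write $v=v_2v_1$, where $v_1:E_2\rightarrow E_*$ and $v_2:E_*\rightarrow E_3$ have degree $f$. Then $E_*[f]=C_1\oplus C_2$ with $C_1=\ker v_1^\vee$ and $C_2=\ker v_2$. For a primitive $f$-th root of unity $\zeta$ define
\[\beta_\zeta(v,\theta)=\sum_{\substack{t_1\in C_1,\ t_2\in C_2\\ e_f(t_1,t_2)=\zeta}}[E_*,t_1+t_2,\theta],\]
where $e_f$ is the Weil pairing. This is homogeneous of degree $a$ in $\theta$, and
\begin{equation}\label{beta}
\beta_\zeta(v^\vee,\theta)=\beta_{\zeta^{-1}}(v,\theta),\qquad\sigma\beta_\zeta(v,\theta)=\beta_{\sigma\zeta}(\sigma v,\sigma\theta).
\end{equation}

\begin{lemma}\label{eigen}
Let $\ell\equiv1\pmod f$ be a prime. For a subgroup $C\subset E_2$ of order $\ell$, let $v_C:E_2/C\rightarrow E_3/v(C)$ be the induced isogeny. Then
$\sum_C\beta_\zeta(v_C,\theta)=(\ell^n+\ell^{1-n})\beta_\zeta(v,\theta)$.
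\end{lemma}

\begin{proof}
As $\Lambda'$ runs over the lattices containing $\Lambda$ with index $\ell$, the lattices $\ell\Lambda'$ cover each element of $\ell\Lambda$ exactly $\ell+1$ times, and the other elements of $\Lambda$ once. Therefore
\[\sum_{\Lambda'}\cG(\Lambda',t)=\ell^n\cG(\Lambda,t)+\ell^{1-n}\cG(\Lambda,\ell t).\]
Since $\ell\equiv1\pmod f$, we have $\ell t=t$ on $f$-torsion, and $\ell$-isogenies preserve $e_f$. By \eqref{regulator}, the two sides of the lemma have the same regulator, and so do all their conjugates.
\end{proof}

Let $K$ be an imaginary quadratic field of discriminant $D$ in which the primes dividing $f$ split. Its Hilbert class field $H$ is unramified at these primes, so it is linearly disjoint from $L=\Q(\mu_f)$. Fix an ideal $\mathfrak f$ with $\cO_K/\mathfrak f\simeq\Z/f\Z$, and an elliptic curve $E_3$ with complex multiplication by $\cO_K$; we always normalize the action of $\cO_K$ by means of the Lie algebra. For $\zeta\in\mu_f$ of exact order $f_0$, let $\mathfrak f_0\mid\mathfrak f$ be the ideal of norm $f_0$, let $v$ be the isogeny to $E_3$ whose dual has kernel $E_3[\mathfrak f_0^2]$, and put
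\[\xi_\zeta=\beta_\zeta(v,\sqrt D).\]
By \eqref{beta}, we have $\sigma\xi_\zeta=\xi_{\sigma\zeta}$ for $\sigma\in\Gal(\Qb/H)$. In particular $\xi_\zeta\in\HM^1(HL,n)$. The next result is a variant of those of \cite{Den}.

\begin{proposition}\label{span}
The elements $\tau\xi_\zeta$, for $\tau\in\Gal(HL/KL)$ and $\zeta\in\mu_f$, span $\HM^1(HL,n)$.
\end{proposition}

\begin{proof}
Their span is stable under the abelian group $G=\Gal(HL/K)=\Gal(H/K)\times\Gal(L/\Q)$, whose order is the dimension of $\HM^1(HL,n)$. So it is enough to show that each character of $G$ occurs in it. Such a character is given by an ideal class character $\chi$ and a Dirichlet character $\psi$. Replacing $f$ by a divisor, we may assume that $\psi$ is primitive modulo $f$. Write the Weil pairing of $\C/\mathfrak a$ additively, as $e(\gamma/f,\gamma'/f)=\langle\gamma,\gamma'\rangle\bmod f$. By \eqref{regulator}, \eqref{beta} and the theory of complex multiplication, it suffices to prove that
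\begin{equation}\label{charsum}
\sum_{[\mathfrak a]}\chi(\mathfrak a)\sum_{t_1,t_2}\psi(e(t_1,t_2))\,\cG(\mathfrak a,t_1+t_2)\neq0,
\end{equation}
where $t_1$ and $t_2$ run over the $\mathfrak f$-torsion and the $\bar{\mathfrak f}$-torsion of $\C/\mathfrak a$.

For $\gamma\in\mathfrak a$, decompose $\gamma/f=g_1+g_2$ in the same way. If $\mathfrak g(\psi)\neq0$ is the Gauss sum, then
\[\sum_{t_1,t_2}\psi(e(t_1,t_2))e^{2\pi i\langle t_1+t_2,\gamma\rangle}=\mathfrak g(\psi)^2\,\bar\psi(-e(g_1,g_2)).\]
Choose $\omega\in\cO_K$ congruent to $1$ modulo $\mathfrak f$ and to $0$ modulo $\bar{\mathfrak f}$, and write $\omega-\bar\omega=\kappa\sqrt D$. The integer $\kappa$ is prime to $f$, because $(\omega-\bar\omega)^2\equiv1\pmod f$. Since $g_1=\omega\gamma/f$ and $\vol(\mathfrak a)=\mathrm N\mathfrak a\sqrt{|D|}/2$, we find $e(g_1,g_2)=\langle\omega\gamma,\gamma\rangle=-\kappa\,\mathrm N(\gamma\mathfrak a^{-1})$. Thus the sum in \eqref{charsum} is a non-zero multiple of
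$\sum_{\mathfrak b}\bar\chi(\mathfrak b)\bar\psi(\mathrm N\mathfrak b)\,\mathrm N\mathfrak b^{-n}$,
the sum being over the integral ideals of $K$. This is an absolutely convergent Euler product, so it is not zero.
\end{proof}

\section{Graphs of isogenies}\label{sec:Hecke}

The goal of this section is to show that, modulo cycles which the Eisenstein symbol does not see, graphs of isogenies satisfy the same linear relations as Hecke operators on cusp forms. We use the intersection theory of \cite{Fulton} and \cite{Vistoli}.

\subsection{The generating series}
Fix an even integer $r\geq2$. Let $\cM$ be the moduli stack of elliptic curves, let $E$ and $E'$ be the two universal curves over $B=\cM\times\cM$, and put $\cA=E^r\times_BE'^r$ and $\varepsilon=\varepsilon_E\varepsilon_{E'}$. For $m\geq1$, let $\cH_m$ be the stack of isogenies $x:E\rightarrow E'$ of degree $m$. It is finite \'etale over each factor $\cM$, and finite and unramified over $B$. Let $\iota_m:\cA|_{\cH_m}\rightarrow\cA$ be the natural map, and let $\gamma_x\in\CH^r(\cA|_{\cH_m})$ be the image under $\varepsilon$ of the graph of $x^r:E^r\rightarrow E'^r$. The cohomology class of $\gamma_x$ on a fibre is $\Sym^r(x)$.

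\begin{definition}
A class in $\CH^{r+1}(\cA)$ is \emph{null} if it is a sum of classes $\iota_{m*}z$, where $z\in\CH^r(\cA|_{\cH_m})$ is homologically trivial on every geometric fibre. We denote by $\CHb(\cA)$ the quotient of $\CH^{r+1}(\cA)$ by the null classes, and by $\Gamma_m$ the image of $\iota_{m*}\gamma_x$ in it.
\end{definition}

The same definition of null classes applies over finite \'etale covers of $B$. Null classes are preserved by $\varepsilon$, and by pull-back and push-forward along these covers.

\begin{theorem}\label{Hecke}
For every linear map $\lambda:\CHb(\cA)\rightarrow\C$, the series $\sum_{m\geq1}\lambda(\Gamma_m)q^m$ belongs to $S_{r+2}(\SL_2(\Z))$.
\end{theorem}

We will use two simple facts.

\begin{lemma}\label{facts}
\emph{(1)} Let $\cH$ be a connected finite \'etale cover of a component of $\cH_m$, and let $z\in\CH^r(\cA|_{\cH})$. Then there is $c\in\Q$ such that $\varepsilon z-c\gamma_x$ is homologically trivial on every fibre.

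\emph{(2)} If $i:E^{r-1}\rightarrow E^r$ is a homomorphism given by an integral matrix, then the relative correspondence $\varepsilon_E\circ i_*$ is zero.
\end{lemma}

\begin{proof}
The fibrewise class of $\varepsilon z$ is an element of $\Hom(\Sym^rH_1(E),\Sym^rH_1(E'))$ invariant under a subgroup of finite index in $\SL_2(\Z)$. Schur's lemma gives (1). By \cite{DM} and \cite{Kun}, the relative Chow motive of $E^j$ is the symmetric algebra on $h^1(E)\otimes\Q^j$, functorially in $\Q^j$. The image of $\varepsilon_E$ is the summand $\bigwedge^rh^1(E)\otimes\bigwedge^r\Q^r$. It is killed by $i^*$ because $\bigwedge^r\Q^{r-1}=0$, and (2) follows by transposition.
\end{proof}

\subsection{Level three}
Let $\cM_3$ be the stack of pairs $(E,\eta)$ with $\eta\in\Pic^0(E)$ of exact order $3$, and let $\cA_3$ be the pull-back of $\cA$ to $B_3=\cM_3\times\cM_3$. Define $\Gamma'_m\in\CHb(\cA_3)$ as we defined $\Gamma_m$, but using only the isogenies with $x^*\eta'=\eta$. Let $\Gamma_m^{\mathrm{cyc}}$ be the contribution of the cyclic ones. The stack of these cyclic isogenies is connected, because $\SL_2(\Z/3m\Z)$ acts transitively on the pairs consisting of a point of order $3$ and a cyclic subgroup of order $m$ not containing it. Its image is an irreducible divisor $\Delta_m\subset B_3$. At the generic point of $\Delta_m$ we have $\Hom(E,E')=\Z x$, so these divisors are distinct. Every isogeny with $x^*\eta'=\eta$ is uniquely of the form $\pm jx_0$, with $j\geq1$ prime to $3$, $x_0$ cyclic and $x_0^*\eta'=\eta$. Hence
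\begin{equation}\label{triangular}
\Gamma'_m=\sum_{j^2\mid m,\ 3\nmid j}j^r\,\Gamma^{\mathrm{cyc}}_{m/j^2}.
\end{equation}

\begin{proposition}\label{leading}
If $3m\geq r$, then $\Gamma'_m$ is a linear combination of the $\Gamma'_j$ with $j<m$.
\end{proposition}

\begin{proof}
We construct a cycle $z$ of dimension $r+1$ on $\cA_3$ with the following properties:
\begin{itemize}
\item[(a)] $z$ lies over $\Delta_1\cup\dots\cup\Delta_m$;
\item[(b)] over a geometric generic point of $\Delta_m$, it is a non-zero effective combination of translates of the graph of $x^r$;
\item[(c)] $\varepsilon z=0$ in $\CH^{r+1}(\cA_3)$.
\end{itemize}
This is enough. Indeed, by (a) the cycle $z$ is pushed forward from the stacks of cyclic isogenies of degree $j\leq m$ considered above, so Lemma \ref{facts}(1) gives $\varepsilon z=\sum_{j\leq m}c_j\Gamma_j^{\mathrm{cyc}}$ in $\CHb(\cA_3)$. By (b) we have $c_m\neq0$, and we conclude by (c) and \eqref{triangular}. It suffices to construct $z$ over a finite \'etale cover of $B_3$.

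\emph{The construction.} Consider the Hesse cubic $\cC\subset\mathbb P^2$ defined by
\[F=X_0^3+X_1^3+X_2^3-\mu X_0X_1X_2,\qquad\mu^3\neq27,\]
with origin $(0:1:-1)$. It is the universal curve over $Y(3)$. The group $\mu_3$ acts freely on $\cC$ by $X_j\mapsto\omega^jX_j$. The quotient $E'=\cC/\mu_3$, with the class $\eta'$ of the torsor $\cC\rightarrow E'$, defines a finite \'etale cover $Y(3)\rightarrow\cM_3$. We work over the surface $B'=Y(3)\times Y(3)$, and all products below are fibred over $B'$. On the second factor we use the presentation $E'=\cC/\mu_3$. On the first, let $\tilde E\rightarrow E$ be the isogeny which is the $\mu_3$-torsor of class $\eta$.

Put $\cL=\cO_E(m\cdot0)$, and let $\tilde\cL$ be its pull-back to $\tilde E$. The sections of $\tilde\cL$ on which $\mu_3$ acts through $\omega^j$ form a vector bundle $W_j$ of rank $m$ on $B'$. Let $\mathbb P$ be the bundle of lines in $W_0\oplus W_1\oplus W_2$. For $s=(s_0,s_1,s_2)$, the section $F(s)$ is $\mu_3$-invariant, so it is a section of $\cL^3$ on $E$.

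Let $U\subset\tilde E^r$ be the open set of the points $(P_i)$ whose images $\bar P_i\in E$ are distinct and have non-zero sum. Over $U$, the line bundle $\cL^3(-\sum\bar P_i)$ has degree $3m-r\geq0$ and is fibrewise non-trivial, so its $H^1$ vanishes. Therefore the sections of $\cL^3$ vanishing at all $\bar P_i$ form a subbundle $\mathcal F$, of rank $3m-r$, of the bundle of all sections.

On the smooth variety $\mathbb P\times U\times\cC^r$, with points $(s,(P_i),(R_i))$, let $Z_1$ be the subscheme where each vector $s(P_i)$ lies on the line of $\mathbb A^3$ defined by $R_i$. It is the zero scheme of a section of the bundle
\[\mathcal E=\bigoplus_{i=1}^r\big(\cO^3/\cO_\cC(-1)\big)_{R_i}\otimes\tilde\cL_{P_i}\otimes\cO_{\mathbb P}(1)\]
of rank $2r$. On $Z_1$ the section $F(s)$ vanishes at each $\bar P_i$, because $F(R_i)=0$. Thus it is a section of $\mathcal F\otimes\cO_{\mathbb P}(3)$ over $Z_1$; let $Z\subset Z_1$ be its zero scheme. The localized top Chern classes of these two sections \cite[\S14.1]{Fulton} give a cycle class on $Z$ of dimension
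\[2+(3m-1)+2r-2r-(3m-r)=r+1,\]
whose image in $\mathbb P\times U\times\cC^r$ is $c_{2r}(\mathcal E)\,c_{3m-r}(\mathcal F\otimes\cO_{\mathbb P}(3))$. Represent it by a cycle on $Z$, push this cycle forward to $U\times\cC^r$, and let $\tilde z$ be its closure in $\tilde E^r\times\cC^r$. We define $z$ to be the push-forward of $\tilde z$ to $E^r\times E'^r$.

\emph{Proof of} (a). Let $s\neq0$ satisfy $F(s)=0$ on a geometric fibre. After removing the common zeros of the $s_j$, it defines a $\mu_3$-equivariant morphism $\tilde g:\tilde E\rightarrow\cC$. Its degree is at most $m$, with equality if and only if there are no common zeros. It is not constant, since $\mu_3$ has no fixed point on $\cC$. So $\tilde g$ descends to a map $x+t:E\rightarrow E'$, where $t\in E'$ and $x$ is an isogeny of degree at most $m$ with $x^*\eta'=\eta$. This proves (a).

\emph{Proof of} (b). Over a geometric generic point of $\Delta_m$ there is exactly one such $x$, and it has degree $m$. Hence the $s_j$ have no common zero and $\tilde g^*\cO_\cC(1)\simeq\tilde\cL$. This leaves finitely many possibilities for $t$, and so for the point $s\in\mathbb P$. There is at least one. Indeed, $\cO_\cC(1)$ descends to a line bundle $\cL'$ of degree one on $E'$, and we can choose $t$ with $(x+t)^*\cL'\simeq\cL$. Since $(x+t)^*\eta'=\eta$, the map $x+t$ lifts to an equivariant $\tilde g$, and we take $s_j=\tilde g^*X_j$. For each solution $s$, the equations of $Z_1$ say that $R_i=\tilde g(P_i)$. So the fibre of $Z$ is a non-empty finite union of open subsets of graphs, of dimension $r$. By (a), $Z$ has the expected dimension $r+1$ along this fibre, and there the localized class is the fundamental cycle of $Z$ \cite[Prop.~14.1]{Fulton}. This proves (b).

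\emph{Proof of} (c). By the projective bundle formula, the class of $\tilde z$ on $U\times\cC^r$ is a polynomial in classes pulled back from $U$ and in the classes $c_1(\cO_\cC(1))$ of the $r$ factors $\cC$. It is therefore fixed by the involution $\iota$ which is $[-1]$ on the first factor $\cC$, because this is the linear map exchanging $X_1$ and $X_2$. By the localization sequence, the class $(1-\iota)z$ is supported on the union of the loci $\bar P_i=\bar P_j$ and $\sum\bar P_i=0$. Each of these is the product of $E'^r$ with a copy of $E^{r-1}$ embedded in $E^r$ by an integral matrix. Lemma \ref{facts}(2) now gives $2\varepsilon z=\varepsilon(1-\iota)z=0$.
\end{proof}

\begin{corollary}\label{level3}
For every linear map $\lambda:\CHb(\cA_3)\rightarrow\C$, the series $\sum_{m\geq1}\lambda(\Gamma'_m)q^m$ belongs to $S_{r+2}(\Gamma_1(3))=S_{r+2}(\Gamma_0(3))$.
\end{corollary}

\begin{proof}
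By Proposition \ref{leading}, the span of the $\Gamma_m'$ has dimension at most
\[\lceil r/3\rceil-1=\lfloor(r+2)/3\rfloor-1=\dim S_{r+2}(\Gamma_1(3)).\]
Let $V$ be the local system $\Sym^rH^1$ on $\cM_3$. By the Leray spectral sequence, the K\"unneth formula and Poincar\'e duality,
\[\varepsilon H^{2r+2}(\cA_3,\Q)=H^2(B_3,V\boxtimes V)=\Hom\big(H^1_c(\cM_3,V),H^1(\cM_3,V)\big).\]
The image in this group of a class $\iota_{m*}z$ is the Gysin image of the fibrewise class of $\varepsilon z$, so null classes map to zero. The image of $\Gamma'_m$ is the usual Hecke operator $\mathrm T(m)$ of level $\Gamma_1(3)$, followed by the map $H^1_c\rightarrow H^1$. By the Eichler--Shimura isomorphism, $\Gamma'_m\mapsto\mathrm T(m)$ thus defines a surjection from the span of the $\Gamma'_m$ onto the rational Hecke algebra of $S_{r+2}(\Gamma_1(3))$. It is an isomorphism by the dimension count. The result follows from the duality between Hecke algebras and cusp forms.
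\end{proof}

\subsection{Proof of Theorem \ref{Hecke}}
For a prime $\ell$, summing over the $\ell$-isogenies with source $E'$ gives an operator $T_\ell$ on $\CH^{r+1}(\cA)$, which preserves null classes. An isogeny $x$ of degree $\ell m$ has one factorization ending with an $\ell$-isogeny for each subgroup of order $\ell$ in $\ker x^\vee$. Hence
\[T_\ell\Gamma_m=\Gamma_{\ell m}+\ell^{r+1}\Gamma_{m/\ell},\]
where terms with non-integral index are zero. The span $R$ of the $\Gamma_m$ in $\CHb(\cA)\otimes\C$ is therefore a quotient of the abstract Hecke algebra of weight $r+2$, with $\Gamma_m$ corresponding to $T_m$. We view $R$ as a ring in this way.

For a given $x$, the number of points $\eta'$ of order $3$ with $x^*\eta'\neq0$ is $8$ minus twice the number of subgroups of order $3$ in $\ker x^\vee$. So the push-forward of $\Gamma'_m$ to $\cA$ is $8T_m-2T_3T_{m/3}$, and Corollary \ref{level3} shows that
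\[\Psi=\sum_{m\geq1}(4T_m-T_3T_{m/3})q^m\in R\otimes S_{r+2}(\Gamma_0(3)).\]
Write $\Psi=\sum_g\Psi_g$ according to the newforms $g$ of level $1$ or $3$, and let $4e_g$ be the coefficient of $q$ in $\Psi_g$. For $\ell\neq3$, the classical operator $\mathrm T(\ell)$ multiplies $\Psi$ by $T_\ell$, so $T_\ell\Psi_g=a_\ell(g)\Psi_g$. Since $\sum_ge_g=1$, strong multiplicity one implies that the $e_g$ are orthogonal idempotents and that $\Psi_g=e_g\Psi$. The generating series of the coefficients of $q^{3^j}$ in $\Psi$ is
\begin{equation}\label{Euler3}
\frac{4-T_3X}{1-T_3X+3^{r+1}X^2}.
\end{equation}

Suppose that $g$ has level $3$, so that $a_3(g)^2=3^r$. Over $e_gR$, the series \eqref{Euler3} equals $4/(1-a_3(g)X)$. Comparing coefficients gives $3T_3=4a_3(g)$ and $a_3(g)T_3=4\cdot3^{r+1}$, whence $a_3(g)^2=3^{r+2}$ in $e_gR$. Thus $e_g=0$.

Suppose that $g$ has level $1$. Over $e_gR$, the series \eqref{Euler3} equals $(4+cX)/(1-a_3(g)X+3^{r+1}X^2)$ for some $c\in e_gR$. After clearing denominators, the coefficient of $X^3$ gives $c=-T_3$, and then that of $X$ gives $T_3=a_3(g)$.

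It follows that $T_m=\sum_ga_m(g)e_g$ for all $m$, the sum being over the eigenforms of level $1$. This proves the theorem. \qed

\section{Eisenstein symbols and Jacobi forms}\label{sec:Jacobi}

In this section we restrict the relations of Theorem \ref{Hecke} to a modular curve and pair them with the Eisenstein symbol.

Let $S$ be a curve, finite and \'etale over $\cM$, with universal elliptic curve $E$. Let $w:E\rightarrow E'$ be an isogeny of degree $M$ over $S$. Let $E_*$ be a third elliptic curve over $S$, with a fixed isogeny to $E'$, and let $t$ be a torsion section of $E_*$. For $s\in S(\Qb)$ and $x\in\Hom(E_s,E'_s)$ put
\[(x,w)=xw^\vee+wx^\vee\in\Z,\qquad\theta_x=xw^\vee-wx^\vee.\]
Then $\theta_x$ has trace zero and $\theta_x^2=(x,w)^2-4M\deg x$, which is negative unless $x\in\Q w$. For integers $l,b$ with $b^2<4Ml$ define
\[c(l,b)=\sum_{\substack{(s,x)\\ \deg x=l,\ (x,w)=b}}[s]\cup[E_{*,s},t_s,\theta_x]\in\HM^3(S,n+1).\]
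The sum is finite, as it only involves CM points of bounded discriminant.

\begin{proposition}\label{Jacobi}
For every linear map $\lambda:\HM^3(S,n+1)\rightarrow\C$, the series
\[\phi(\tau,z)=\sum_{b^2<4Ml}\lambda(c(l,b))\,q^le^{2\pi ibz},\qquad q=e^{2\pi i\tau},\]
is a Jacobi cusp form of weight $n+1$ and index $M$.
\end{proposition}

\begin{proof}
Define polynomials $p_\nu$ by $(1-bX+dX^2)^{-n}=\sum_{\nu\geq0}p_\nu(b,d)X^\nu$. We first show that the development coefficients
\[\phi_\nu=\sum_{l,b}p_\nu(b,Ml)\,\lambda(c(l,b))\,q^l\]
belong to $S_{n+1+\nu}(\SL_2(\Z))$. Put $r=a+\nu$. If $r$ is odd then $\phi_\nu=0$, by the symmetry $x\mapsto-x$. So assume that $r$ is even; then $r\geq2$.

The functions $\deg x$, $(x,w)$ and $\theta_x$ extend to the four-dimensional quadratic space $\Hom(H_1(E_s),H_1(E'_s))$. The coordinates of $\theta_x^a\in\Sym^{2a}H^1(E_{*,s})$ are harmonic polynomials $h(x)$ of degree $a$, invariant under translation by $w$. By the Kelvin transform, $h(x)\deg(x)^{-a-1}$ is harmonic, hence so is $h(x)\deg(w-x)^{-n}$. Expanding the latter at $x=0$, we see that
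\[x\longmapsto p_\nu((x,w),M\deg x)\cdot\theta_x^a\]
is a harmonic polynomial of degree $r$. The harmonic polynomials of degree $r$ on this space are exactly the linear functions of $\Sym^r(x)$. So this polynomial equals $\rho(\Sym^r(x))$ for a unique linear map $\rho$, which is $\SL_2$-equivariant once the three curves are identified by means of the given isogenies. By the first fundamental theorem of invariant theory, the $\SL_2$-invariants in the cohomology of a power of $E$ are polynomials in the classes of zero sections and diagonals. Hence $\rho$ is induced by an algebraic correspondence over $S$ from $E^r\times_SE'^r$ to $E_*^{2a}$, which we again denote by $\rho$.

Let $g:S\rightarrow B$ be the map classifying $(E,E')$, let $\pi:E_*^{2a}\rightarrow S$ be the projection, and define
\[\Theta:\CH^{r+1}(\cA)\longrightarrow\HM^3(S,n+1),\qquad\Theta(z)=\pi_*\big(\Eis(t)\cup\rho(g^*z)\big).\]
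We compute $\Theta(\iota_{l*}z)$ for $z\in\CH^r(\cA|_{\cH_l})$. The scheme $S\times_B\cH_l$ parametrizes the pairs $(s,x)$ with $\deg x=l$. The pairs with $x\in\Q w$ form an open and closed subscheme, \'etale over $S$. By the excess intersection formula, its contribution to $g^*\iota_{l*}z$ is a multiple of the first Chern class of the normal bundle of $\cH_l$. This bundle is a power of the Hodge bundle, which is torsion on $\cM$, so the contribution is zero. The other pairs are isolated reduced points: locally on the upper half plane they are cut out by the fixed point equation of a non-scalar rational matrix, whose roots $\tau$ and $\bar\tau$ are distinct. Therefore
\[\Theta(\iota_{l*}z)=\sum_{(s,x),\ x\notin\Q w}[s]\cup\pi_*\big(\Eis(t_s)\cup\rho(z_{(s,x)})\big).\]
By Section \ref{sec:Eis}, each term depends only on the cohomology class of the fibre $z_{(s,x)}$. Thus $\Theta$ kills null classes, and $\Theta(\Gamma_l)=\sum_bp_\nu(b,Ml)c(l,b)$. Theorem \ref{Hecke} now gives $\phi_\nu\in S_{r+2}(\SL_2(\Z))$, as claimed.

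Expand formally $\phi=\sum_\nu\chi_\nu(\tau)z^\nu$. By \cite[\S3]{EZ}, each $\chi_\nu$ is a linear combination of derivatives of the $\phi_{\nu'}$ with $\nu'\leq\nu$, so it converges on the upper half plane. Moreover, the modularity of all the $\phi_\nu$ is equivalent to the modular transformation law of weight $n+1$ and index $M$ for the power series $\sum_\nu\chi_\nu(\tau)z^\nu$.

It remains to check the elliptic transformation law and convergence. The substitution $x\mapsto x+w$ does not change $\theta_x$, so $c(l,b)$ depends only on $b^2-4Ml$ and on $b\bmod2M$. Hence, formally,
\[\phi=\sum_{j\bmod2M}h_j(\tau)\vartheta_j(\tau,z),\qquad\vartheta_j=\sum_{b\equiv j\ (2M)}q^{b^2/4M}e^{2\pi ibz},\]
where the $h_j$ are power series in $q^{1/4M}$ without constant term. For fixed $\tau$, a non-zero combination of the $\vartheta_j$ has exactly $2M$ zeros modulo $\Z+\Z\tau$, and their sum is $0$. So it cannot vanish at $z=0$ to order exactly $2M-1$, or to order greater than $2M$. Consequently the matrix $(\partial_z^\nu\vartheta_j(\tau,0))$, with $\nu\in\{0,\dots,2M-2,2M\}$, is invertible for all $\tau$. Cramer's rule expresses the $h_j$ in terms of the $\chi_\nu$, and shows that they converge on the upper half plane. Thus $\phi$ is a Jacobi cusp form.
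\end{proof}

\section{The vanishing theorem}\label{sec:vanishing}

\subsection{A paramodular generating series}
Fix $N,f\geq1$ and a primitive $f$-th root of unity $\zeta$. Put $M=Nf^2$, $X=X_0(N)$ and $Y=Y_0(N)$. We consider quadruples of isogenies of elliptic curves over $\Qb$
\[E_0\xrightarrow{\ u\ }E_1\xrightarrow{\ y\ }E_2\xrightarrow{\ v\ }E_3,\qquad E_0\xrightarrow{\ x\ }E_3,\]
where $u$ is cyclic of degree $N$ and $v$ is cyclic of degree $f^2$. We put $w=vyu$ and $\theta=xw^\vee-wx^\vee$. For integers $l,m\geq1$ and $b$ with $b^2<4Mlm$, let $\cZ(l,b,m)$ be the groupoid of the quadruples with
\[\deg x=l,\qquad(x,w)=b,\qquad\deg y=m.\]
It has finitely many isomorphism classes. Viewing $u$ as a point of $Y$, define
\[A_\zeta(l,b,m)=\sum_{(u,v,x,y)\in\cZ(l,b,m)}\frac{1}{\#\Aut(u,v,x,y)}\,[u]\cup\beta_\zeta(v,\theta)\in\HM^3(X,n+1).\]

We will use the following result, which is \cite[Thm.~1.1]{AIP}; the assertion on cuspidality is contained in \cite[Lemma~3.1]{AIP}.

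\begin{theorem}[Aoki--Ibukiyama--Poor]\label{AIP}
For each $m\geq1$, let $\sum_{l,b}c(l,b,m)q^le^{2\pi ibz}$ be a Jacobi cusp form of weight $k$ and index $Mm$. Suppose that there is a sign $\epsilon$ with $c(l,b,m)=\epsilon\,c(m,b,l)$ for all $l,b,m$. Then $\sum c(l,b,m)e^{2\pi i(l\tau+bz+Mm\tau')}$ converges to a Siegel cusp form of degree two and weight $k$ for the paramodular group of level $M$.
\end{theorem}

\begin{proposition}\label{Siegel}
Let $\lambda:\HM^3(X,n+1)\rightarrow\C$ be a linear map which factors through restriction to $Y$. Then the numbers $\lambda(A_\zeta(l,b,m))$ are the Fourier coefficients of a paramodular cusp form of weight $n+1$ and level $M$.
\end{proposition}

\begin{proof}
Fix $m$. The stack of triples $(u,y,v)$ with $\deg y=m$ is finite \'etale over $\cM$. Choose a finite \'etale cover $S$ of it, of constant degree $d$, such that $S$ is a scheme and $E_*[f]$ is constant over $S$. Apply the construction of Section \ref{sec:Jacobi} to each component of $S$, with the isogeny $w$ of degree $Mm$ and each of the sections $t=t_1+t_2$ occurring in $\beta_\zeta$. Summing the classes $c(l,b)$ and pushing forward along the finite map $S\rightarrow Y$, we get the restriction of $d\cdot A_\zeta(l,b,m)$. By Proposition \ref{Jacobi}, the series $\sum_{l,b}\lambda(A_\zeta(l,b,m))q^le^{2\pi ibz}$ is a Jacobi cusp form of weight $n+1$ and index $Mm$.

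The map $(u,v,x,y)\mapsto(u^\vee,v^\vee,y,x)$ is an equivalence $\cZ(l,b,m)\simeq\cZ(m,b,l)$. It replaces $\theta$ by
\[yux^\vee v-v^\vee xu^\vee y^\vee=-v^{-1}\theta v.\]
If $w_N$ is the Fricke involution of $X$, then \eqref{beta} gives
\[A_\zeta(m,b,l)=(-1)^a\,w_NA_{\zeta^{-1}}(l,b,m).\]
Since $w_N$ preserves $Y$, we may assume that $\lambda\circ w_N=\pm\lambda$. Then Theorem \ref{AIP} applies to both $\lambda(A_\zeta+A_{\zeta^{-1}})$ and $\lambda(A_\zeta-A_{\zeta^{-1}})$, and the result follows by adding.
\end{proof}

\subsection{Growth of the coefficients}
From now on $T_\ell$ denotes the usual Hecke correspondence on $X$.

\begin{lemma}\label{recursion}
Put $D=b^2-4Mlm$. If $\ell\nmid2M$ is a prime with $\ell\equiv1\pmod f$ and $\left(\frac D\ell\right)=-1$, then
\[A_\zeta(\ell l,\ell b,\ell m)=\big(\ell^{2n-1}+1+\ell^{n-1}T_\ell\big)A_\zeta(l,b,m).\]
\end{lemma}

\begin{proof}
For an object of $\cZ(\ell l,\ell b,\ell m)$ we have $\deg(ix+jw)=\ell(li^2+bij+Mmj^2)$, and this is exactly divisible by $\ell$ unless $i\equiv j\equiv0\pmod\ell$. So $x$ and $w$ span a two-dimensional space of singular maps $E_0[\ell]\rightarrow E_3[\ell]$. The non-zero maps in such a space have either a common kernel or a common image, and not both.

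In the first case, $x$ and $y$ factor through compatible $\ell$-isogenies with sources $E_0$ and $E_1$. Thus these objects are equivalent to pairs consisting of an object $(u',v,x',y')$ of $\cZ(l,b,m)$ and a subgroup of order $\ell$ of its first curve, and $u$ is the corresponding point of the divisor $T_\ell u'$. Since $\theta=\ell\theta'$, they contribute $\ell^aT_\ell A_\zeta(l,b,m)$.

In the second case, $x$ and $y$ factor through compatible $\ell$-isogenies with targets $E_3$ and $E_2$. These objects are equivalent to pairs consisting of an object $(u,v',x',y')$ of $\cZ(l,b,m)$ and a subgroup $C$ of order $\ell$ in the source of $v'$, with $v=v'_C$. Again $\theta=\ell\theta'$, so by Lemma \ref{eigen} they contribute $\ell^a(\ell^n+\ell^{1-n})A_\zeta(l,b,m)$.
\end{proof}

\begin{proposition}\label{vanishing}
If $\Q(\sqrt{b^2-4Mlm})$ is not contained in $\Q(\mu_f)$, then $A_\zeta(l,b,m)$ restricts to zero on $Y$.
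\end{proposition}

\begin{proof}
Write $A=A_\zeta(l,b,m)$, and suppose that $\lambda(A)\neq0$ for some $\lambda$ as in Proposition \ref{Siegel}.

We first note that $\lambda(T_\ell A)=O(\ell)$ for primes $\ell\nmid N$. Indeed, $T_\ell A$ depends linearly on the class of $T_\ell$ in $\Pic(X\times X)\otimes\Q$. The class $T_\ell-(\ell+1)(\infty\times X+X\times\infty)$ is trivial on $\infty\times X$ and on $X\times\infty$, so it lies in the finite dimensional subspace $\End(J_0(N))\otimes\Q$. The $T_\ell$ are simultaneously diagonalizable on $H^1(X,\C)$, with eigenvalues of absolute value at most $\ell+1$, so their coordinates in this subspace are $O(\ell)$.

By Lemma \ref{recursion} and the hypothesis, there is a set of primes $\ell$ of positive density for which
\[c_\ell:=\lambda(A_\zeta(\ell l,\ell b,\ell m))=\ell^{2n-1}\lambda(A)+O(\ell^n).\]
Summing over these primes gives $\sum_{\ell\leq R}|c_\ell|^2\gg R^{4n-1}/\log R$ as $R\rightarrow\infty$.

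On the other hand, let $\Phi(Z)=\sum_Tc(T)e^{2\pi i\tr(TZ)}$ be the cusp form of Proposition \ref{Siegel}. The function $\det(\mathrm{Im}\,Z)^{n+1}|\Phi(Z)|^2$ is bounded. Parseval's identity at $\mathrm{Im}\,Z=R^{-1}I_2$ therefore gives
\[\sum_T|c(T)|^2e^{-4\pi\tr(T)/R}\ll R^{2n+2},\]
and in particular $\sum_{\ell\leq R}|c_\ell|^2\ll R^{2n+2}$. Since $4n-1>2n+2$ for $n\geq2$, this is a contradiction.
\end{proof}

\subsection{The main result}
We can now prove the results stated in the introduction.

\begin{theorem}\label{main}
Let $K$ be an imaginary quadratic field in which all primes dividing $Nf$ split, let $H$ be its Hilbert class field and put $L=\Q(\mu_f)$. For every Heegner point $Q\in X_0(N)(H)$ and every $\xi\in\HM^1(HL,n)$ we have
\[\sum_{\sigma\in\Gal(HL/L)}([\sigma Q]-[\infty])\cup\sigma\xi=0.\]
\end{theorem}

\begin{proof}
Put $J(\xi)=\sum_\sigma[\sigma Q]\cup\sigma\xi\in\HM^3(X,n+1)$. It is enough to show that $J(\xi)$ restricts to zero on $Y$. Indeed, the localization sequence then gives $J(\xi)=\sum_c[c]\cup\xi_c$, where $c$ runs over the cusps and $\xi_c\in\cK$. By the Manin--Drinfeld theorem this equals $[\infty]\cup\sum_c\xi_c$, and pushing forward to a point shows that $\sum_c\xi_c=\sum_\sigma\sigma\xi$.

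The isogeny representing $Q$ has as kernel the $\bar{\mathfrak n}$-torsion, for an ideal $\mathfrak n$ with $\cO_K/\mathfrak n\simeq\Z/N\Z$. Choose $\mathfrak f$ of norm $f$ such that $\mathfrak n\mathfrak f^2$ is primitive, and choose $E_3$ as in Section \ref{sec:Eis}. By Proposition \ref{span} we may assume that $\xi=\tau^{-1}\xi_\zeta$, with $\tau\in\Gal(HL/KL)$. Since $\Gal(HL/L)\simeq\Gal(H/Q\!\!\!\!\phantom{\Q})$ is the same group for all divisors of $f$, namely $\Gal(H/\Q)$, we may replace $f$ by the order of $\zeta$, and so assume that $\zeta$ is primitive.

Let $D$ be the discriminant of $K$, and let $\mathfrak m$ be a primitive ideal prime to $MD$, of norm $m$. The primitive ideal $\mathfrak f^2\mathfrak m\mathfrak n$ has a basis $Mm$, $\alpha=(b+\sqrt D)/2$. Put $l=\mathrm N(\alpha)/Mm$, so that $b^2-4Mlm=D$. For an object of $\cZ(l,b,m)$, the endomorphism
\[xw^\vee=x\,u^\vee y^\vee v^\vee\]
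of its last curve has trace $b$ and degree $Mlm$. So this curve has complex multiplication by $\Z[\alpha]=\cO_K$, and $xw^\vee$ is either $\alpha$ or $\bar\alpha$. Suppose it is $\alpha$, so that $\theta=\sqrt D$. The kernel of $\alpha$ is cyclic, so it has a unique subgroup of each possible order. Hence the kernels of $v^\vee$, $y^\vee$ and $u^\vee$ are the $\mathfrak f^2$-torsion, the $\mathfrak m$-torsion and the $\mathfrak n$-torsion, and the object is determined by its last curve. Conversely, every curve with complex multiplication by $\cO_K$ occurs. Complex conjugation exchanges the cases $\alpha$ and $\bar\alpha$. It follows that $\Gal(H/\Q)$ permutes the isomorphism classes of $\cZ(l,b,m)$ simply transitively, and that all automorphism groups are $\cO_K^\times$.

Consider the object with last curve $E_3$ and $\theta=\sqrt D$. For it we have $\beta_\zeta(v,\theta)=\xi_\zeta$, and $u$ is the Heegner point with source $E_3/E_3[\mathfrak f^2\mathfrak m\mathfrak n]$ and kernel the $\bar{\mathfrak n}$-torsion. Every ideal class contains an ideal $\mathfrak m$ as above, so we can choose $\mathfrak m$ such that $u=\tau Q$. Then
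\[\#\cO_K^\times\cdot A_\zeta(l,b,m)=\sum_{\sigma\in\Gal(HL/L)}[\sigma\tau Q]\cup\sigma\xi_\zeta=J(\tau^{-1}\xi_\zeta).\]
As $K$ is not contained in $L$, this class restricts to zero on $Y$ by Proposition \ref{vanishing}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corintro}]
For even $m$ the group $K_m(F)$ is torsion. For $m=2n-1$, the Chern character identifies the product with $([P]-[0])\cup\xi$, so we have to prove \eqref{prediction}.

Choose $f$ with $F\subset\Q(\mu_f)$. Let $N$ be the conductor of $E$, and let $\pi:X_0(N)\rightarrow E$ be a modular parametrization with $\pi(\infty)=0$. The sign of the functional equation of $E$ is $-1$. So by \cite{FH} there is an imaginary quadratic field $K$, in which all primes dividing $2Nf$ split, such that the quadratic twist $E^K$ satisfies $L(E^K,1)\neq0$. By \cite{GZ} and \cite{Kol}, the space $E(K)\otimes\Q=E(\Q)\otimes\Q$ has dimension one, and it is spanned by the trace of $\pi(Q)$ from $H$ to $K$. It is therefore also spanned by $P_0=\sum_{\sigma\in\Gal(H/\Q)}\pi(\sigma Q)$. Apply Theorem \ref{main} to $\xi$, which is fixed by $\Gal(HL/L)$, and push forward by $\pi$. We get $([P_0]-[0])\cup\xi=0$, and the result follows because $P\mapsto[P]-[0]$ is a homomorphism.
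\end{proof}

\begin{remark}
Let $E$, $F$ and $m$ be as in Corollary \ref{corintro}, and let $P\neq0$. By the localization sequence, the corollary says that for every $\xi\in K_m(F)\otimes\Q$ there is an element of $K_{m+1}(E_F\smallsetminus\{0,P\})\otimes\Q$ with residue $\xi$ at $P$ and $-\xi$ at $0$. Our proof does not exhibit such an element.
\end{remark}

\begin{remark}
We do not prove Conjecture \ref{conj} in full. The method reaches only CM points, so it gives no information on \eqref{prediction} for the rational points of a curve of rank at least two. The hypothesis $n\geq2$ is used both for Borel's theorem and in the last inequality of the proof of Proposition \ref{vanishing}, so the argument does not apply to $SK_1$.
\end{remark}

\end{document}
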